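\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{keylemma}{Key Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sh}{\mathsf{s}}
\newcommand{\hL}{\widehat{\Lambda}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\Sym}{Sym}
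\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Petrie's conjecture for tori of rank four]{Deformed Dirac operators and Petrie's conjecture for tori of rank four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Petrie conjectured in 1972 that a homotopy $\CP^n$ with a non-trivial smooth circle action has total Pontryagin class $(1+x^2)^{n+1}$. We prove this conclusion, for every $n$, when a torus of rank four acts effectively. The best previous result, due to Dessai and Wilking, requires a torus of rank greater than $(n+1)/4$. The proof assembles the indices of Dirac operators deformed along the orbits into one Laurent polynomial, whose Newton polytope is controlled by the isotropy representations. The Sylvester--Gallai theorem then constrains the faces of this polytope. For tori of rank two and three we obtain the same conclusion under a hypothesis at a single fixed point. The conjecture for circle actions is not settled here.
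\end{abstract}

\maketitle

\section*{Introduction}

This article concerns the restrictions that a torus action places on the Pontryagin classes of a manifold with the cohomology of $\CP^n$. By a \emph{cohomology projective space} we mean a closed smooth $2n$-manifold $M$ with $H^*(M;\bZ)=\bZ[x]/(x^{n+1})$, where $\deg x=2$. Such manifolds are plentiful: for each $n\ge4$, infinitely many total Pontryagin classes occur among manifolds homotopy equivalent to $\CP^n$ \cite{Hsiang}. Petrie \cite{Petrie1} conjectured that symmetry removes this freedom, so that a homotopy $\CP^n$ with a non-trivial smooth circle action satisfies
\begin{equation}\label{eq:P}\tag{P}
p(M)=(1+x^2)^{n+1}.
\end{equation}

The conjecture is known for $n\le4$ \cite{Dejter,James}, for actions with at most four fixed components (see \cite{Masuda} and the references there), and in the presence of an invariant stable complex structure with $c_1=(n+1)x$ \cite{Hattori}. Without such hypotheses, progress has been measured by the rank $r$ of a torus that is required to act. Petrie \cite{Petrie2} obtained \eqref{eq:P} for $r=n$. Dessai and Wilking \cite{DW}, using elliptic genera, obtained it for $r>(n+1)/4$. To our knowledge it has remained open whether any rank independent of $n$ is sufficient.

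We answer this question. \emph{If a torus of rank $4$ acts smoothly and effectively on a cohomology projective space of any dimension, then \eqref{eq:P} holds} (Theorem \ref{thm:main}). In particular, a homotopy $\CP^n$ with non-standard Pontryagin classes admits no effective action of a compact Lie group of dimension greater than $21$. This falls short of Petrie's conjecture itself. For ranks $2$ and $3$ we need an assumption on the weights at one fixed point (Corollary \ref{cor:local}), and for circles we prove nothing new.

The main tool is the deformation $\sD+\mathrm{i}f\mathsf{c}(\nu_M)$ of a Dirac operator by an orbital vector field, whose index theory is due to Braverman \cite{Braverman}. The commutator of $\sD$ with $\mathsf{c}(\nu_M)$ differentiates only along the orbits. Loizides, Rodsphon and Song \cite{LRS} used this fact to write the index as a KK-product, with one factor depending only on $\sD$ and the other only on $\nu$. One may therefore keep $\sD$ fixed, move $\nu$, and cut out pieces of the manifold, as long as no zero of $\nu_M$ escapes.

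We use this freedom for all $\nu\in\ft$ at once. For $(\eta,\nu)\in\bR\oplus\ft$ we retain those zeros of $\nu_M$ at which the Hopf bundle has weight less than $\eta$. The resulting index is constant on the chambers of a hyperplane arrangement, and its jumps across the walls are supported in half-spaces. When $r\ge2$, a connectedness argument converts these facts into a Laurent polynomial $\psi$ in $r+1$ variables (Theorem \ref{thm:psi}). Its specializations are the functions $\psi_a$ with which Petrie \cite{Petrie1} compared the isotropy representations to those of a linear action. The essential point is that its Newton polytope projects \emph{exactly} onto theirs.

If this polytope has empty interior, then $\psi$ splits into cyclotomic factors, and an estimate on their orders gives \eqref{eq:P}. When $r\ge4$, the Sylvester--Gallai theorem supplies enough fixed submanifolds to which this reasoning applies. The half-space estimates go back to Atiyah and Hirzebruch \cite{AH} and Witten \cite{Witten}, and were applied to Petrie's problem by Hattori \cite{Hattori}. Seeking a dimension-independent bound by passing to a submanifold on which the isotropy representation splits is in the spirit of the work of Kennard, Wiemeler and Wilking on positive curvature \cite{KWW}.

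\medskip
The material is arranged in four sections and an appendix.

$\bullet$ \emph{Section \ref{sec:1}} recalls the fixed point data of a torus action on a cohomology projective space, and defines its defect from a linear action.

$\bullet$ \emph{Section \ref{sec:2}} states the facts we need about deformed Dirac operators, and uses them to construct $\psi$.

$\bullet$ \emph{Section \ref{sec:3}} draws the first consequences, valid in any rank $r\ge2$.

$\bullet$ \emph{Section \ref{sec:4}} proves the main theorem.

$\bullet$ \emph{Appendix \ref{app}} contains the proof of a classical statement used in Section \ref{sec:1}.

\medskip
\textbf{Notation.} $T$ is a torus of rank $r$, with Lie algebra $\ft$ and weight lattice $\Lambda\subset\ft^*$. Actions are smooth, and \emph{almost effective} means that the kernel is finite. A \emph{direction} is a primitive element $\beta\in\Lambda$, taken up to sign. We write $R=\bQ[\frac12\Lambda]$ for the ring of Laurent polynomials $\sum c_\lambda e^\lambda$, and $K$ for its fraction field. The value of $f\in K$ at the identity, when defined, is $f(1)$. For a Laurent polynomial $f$, the convex hull of its exponents is $\Newt(f)$. For a linear form $\nu$, the \emph{leading part} $f_\nu$ is the sum of the terms of $f$ whose exponents maximize $\nu$. We put $\sh(y)=e^{y/2}-e^{-y/2}$, and $\Res$ is the residue at $x=0$.

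\section{Fixed point data of a cohomology projective space}\label{sec:1}

Let $T$ act on a cohomology projective space $M$ of dimension $2n$. The line bundle $H$ with $c_1(H)=x$ admits a lift of the action \cite{HY}. We fix one, and denote the equivariant first Chern class by $x_T$.

\subsection{The configuration of weights}
The following facts are classical; see Appendix \ref{app}.

\begin{proposition}\label{prop:classical}\leavevmode
\begin{enumerate}[label=\emph{(\alph*)}]
\item Each component of $M^T$ is a cohomology projective space whose cohomology is generated by the restriction of $x$. The weights of $H$ on distinct components are distinct.
\item Let $A\subset\Lambda$ be the set of these weights. Let $F_a$ be the component of weight $a$, let $2(m_a-1)$ be its dimension, and let $N_a$ be its normal bundle. Orient $M$ and $F_a$ by the top powers of $x$, and orient $N_a$ accordingly. Then $\sum_a m_a=n+1$, and the equivariant Euler class of a fibre of $N_a$ is
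\[ \prod_{b\in A\setminus\{a\}}(a-b)^{m_b}\in\Sym(\Lambda). \]
\item $w_2(M)=(n+1)x$ modulo $2$.
\end{enumerate}
\end{proposition}

The Euler class in (b) is, up to sign, the product of the weights of $N_a$. By unique factorization, each of these weights is parallel to some difference $a-b$. The number of weights parallel to a direction $\beta$ is the sum of the $m_b$ over the points $b\neq a$ of $A\cap(a+\bR\beta)$. In particular, the action is almost effective if and only if $A$ affinely spans $\ft^*$.

A \emph{flat} is an affine subspace $Q\subset\ft^*$ spanned by points of $A$. \emph{Lines} and \emph{planes} are flats of dimension $1$ and $2$. Let $T_Q$ be the subtorus whose Lie algebra annihilates the vectors parallel to $Q$. By (a), applied to $T_Q$, there is a component $M_Q$ of $M^{T_Q}$ that contains $F_a$ exactly when $a\in Q$. It is a cohomology projective space with an almost effective action of $T/T_Q$, a torus of rank $\dim Q$. After twisting $H$ by a character, its configuration of weights is a translate of $A\cap Q$. The normal bundle of $F_a$ in $M_Q$ is the part of $N_a$ whose weights are parallel to $Q$.

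\subsection{The defect}
Choose an invariant complex structure on $N_a$, with equivariant Chern roots $y_j+\alpha_j$, where the $\alpha_j\in\Lambda$ are the weights. Put $\sh(N_a)=\pm\prod_j\sh(y_j+\alpha_j)$, with the sign $+$ if and only if the complex orientation is the given one. This does not depend on the complex structure.

\begin{definition}
The \emph{defect} at $a\in A$ is
\[
\Psi_a=\epsilon_a\,\frac{\prod_{b\ne a}\sh(x+a-b)^{m_b}}{\sh(N_a)}\in K[x]/(x^{m_a}),
\qquad\text{where}\quad
\epsilon_a=\widehat A(F_a)\Big(\frac{\sh(x)}{x}\Big)^{m_a}.
\]
Its value at $x=0$ is denoted $\psi_a\in K$.
\end{definition}

For a linear action on $\CP^n$ every $\Psi_a$ equals $1$. In general we group the factors by direction. Given $\beta$, list the classes $\pm(x+a-b)$ with $a-b$ non-zero and parallel to $\beta$, each $m_b$ times, as $\pm x+d_i\beta$ with $d_i>0$ and $1\le i\le q$. Give the corresponding part of $N_a$ the complex structure whose Chern roots are $y_i+d_i'\beta$ with $d_i'>0$. Define
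\begin{equation}\label{eq:factor}
\Psi_{a,\beta}=\prod_{i=1}^q\frac{\sh(\pm x+d_i\beta)}{\sh(y_i+d_i'\beta)},
\qquad
\psi_{a,\beta}=\prod_{i=1}^q\frac{\sh(d_i\beta)}{\sh(d_i'\beta)}.
\end{equation}
Neither depends on the sign of $\beta$. The function $\psi_{a,\beta}$ is \emph{symmetric}, meaning invariant under $e^\lambda\mapsto e^{-\lambda}$, and $\psi_{a,\beta}(1)=\prod_i d_i/d_i'>0$. Proposition \ref{prop:classical}(b) says that $\psi_a(1)=1$. This fixes the signs in the factorizations
\begin{equation}\label{eq:product}
\Psi_a=\epsilon_a\prod_\beta\Psi_{a,\beta},\qquad\psi_a=\prod_\beta\psi_{a,\beta}.
\end{equation}
For a flat $Q\ni a$, the defect of $M_Q$ at $a$ is given by the same formula, with $\beta$ restricted to the directions parallel to $Q$.

\subsection{Significance of the defect}
For $k\in\bZ+\frac{n+1}2$, Proposition \ref{prop:classical}(c) provides a $\mathrm{Spin}^c$ structure with determinant $H^{2k}$. After composition with the squaring map of $T$, the action lifts to it compatibly with the lift to $H$. Let $\sD_k$ be the Dirac operator and $I_k\in R$ its equivariant index. The fixed point formula \cite{AS} reads
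\begin{equation}\label{eq:AS}
I_k=\sum_{a}\int_{F_a}\frac{\widehat A(F_a)\,e^{k(x+a)}}{\sh(N_a)}
=\sum_{a}\Res\frac{e^{k(x+a)}\Psi_a}{P_a},
\qquad P_a=\prod_{b\in A}\sh(x+a-b)^{m_b}.
\end{equation}
Here $P_a\in R[[x]]$ vanishes to order $m_a$, so the residue does not depend on the polynomial chosen to represent $\Psi_a$.

\begin{lemma}\label{lem:enough}
If there is $\phi\in R$ such that $\Psi_a=\phi$ for all $a\in A$, then \eqref{eq:P} holds.
\end{lemma}

\begin{proof}
By \eqref{eq:AS}, near the identity $I_k$ is $\phi$ times the integral of $e^{ky}\prod_b\sh(y-b)^{-m_b}\,dy/2\pi\mathrm i$ over the circle $|y|=1$. Since $\phi(1)=1$, evaluation at the identity gives
\[
\int_M e^{kx}\widehat A(M)=\Res\frac{e^{kx}}{\sh(x)^{n+1}}=\int_M e^{kx}\Big(\frac{x}{\sh(x)}\Big)^{n+1}.
\]
Both sides are polynomials in $k$, so $\widehat A(M)=(x/\sh(x))^{n+1}$. The total $\widehat A$-class determines the rational Pontryagin classes, and $H^*(M;\bZ)$ has no torsion.
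\end{proof}

\section{Deformed Dirac operators and the index polynomial}\label{sec:2}

From now on the action is almost effective and $r\ge2$.

\subsection{Deformed Dirac operators}
For $\nu\in\ft$, let $\nu_M$ be the induced vector field and $M^\nu$ its zero set. Let $U\subset M$ be an invariant open set such that $U^\nu=U\cap M^\nu$ is compact. Give $U$ a complete invariant metric. For a suitable invariant function $f$ growing at infinity, the operator $\sD_k+\mathrm if\mathsf c(\nu_M)$ is Fredholm on each weight space \cite{Braverman}. Its index is a formal series
\[ \Ind_k(U,\nu)=\sum_{\lambda\in\frac12\Lambda}c_\lambda e^\lambda,\qquad c_\lambda\in\bZ. \]
By \cite[Theorem 2.5]{LRS}, it is the KK-product of a class $j^T[\nu]$, determined by the vector field, with the transverse Dirac class of $\sD_k|_U$.

If $\pair\alpha\nu>0$, the \emph{expansion along $\nu$} of $1/\sh(y+\alpha)=-1/\sh(-y-\alpha)$ is
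\begin{equation}\label{eq:expand}
\Big[\frac1{\sh(y+\alpha)}\Big]_\nu=\sum_{j\ge0}e^{-(j+\frac12)(y+\alpha)}.
\end{equation}
We extend $[\,\cdot\,]_\nu$ multiplicatively to fractions whose denominators are products of such factors.

\begin{theorem}[\cite{Atiyah,Braverman,LRS,Paradan}]\label{thm:known}\leavevmode
\begin{enumerate}[label=\emph{(\alph*)}]
\item $\Ind_k(U,\nu)$ is unchanged when $U$ is replaced by a smaller invariant neighborhood of $U^\nu$. It is additive under disjoint unions, and $\Ind_k(M,\nu)=I_k$.
\item If $\nu_t$ is a path in $\ft$ and the sets $U^{\nu_t}$ lie in one compact subset of $U$, then $\Ind_k(U,\nu_t)$ is independent of $t$.
\item If $U^\nu=F_a$, then $\Ind_k(U,\nu)$ is the expansion along $\nu$ of the term indexed by $a$ in \eqref{eq:AS}.
\end{enumerate}
\end{theorem}

Excision in (a) is \cite[Corollary 3.2]{LRS}, and (b) holds because the class $[\nu_t]$ is constant. Both are also instances of Braverman's cobordism invariance. By \cite[Theorem 5.5]{Braverman} or \cite[Theorem 4.1]{LRS}, the index equals that of the deformed transversally elliptic symbol. Part (c) is the standard computation of the latter in terms of the symmetric algebra of $N_a$ \cite{Atiyah}, \cite[Section 5]{Paradan}. We choose the sign convention for $\nu_M$ so that (c) holds with $\nu$ rather than $-\nu$.

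\subsection{Wall crossing, and a key lemma}
To treat all $k$ together, put $\hL=\bZ\oplus\Lambda$ and write $e^{(k,l)}=h^ke^l$. Elements of the dual space $\bR\oplus\ft$ are written $w=(\eta,\nu)$. For $a\in A$ define
\[
u_a=(1,-a)\in\hL,\qquad\pi_a(k,l)=l+ka,\qquad\rho_a(h^ke^l)=e^{k(x+a)+l}\in R[[x]].
\]
Thus $\pi_a$ is the projection along $u_a$, and $\rho_a$ is a ring homomorphism which at $x=0$ applies $\pi_a$ to the exponents. The Laurent polynomial
\[ P=\prod_{a\in A}\sh(u_a)^{m_a} \]
satisfies $\rho_a(P)=P_a$.

Let $Z_a=u_a^\perp=\{\eta=\pair a\nu\}$ and $\cZ=\bigcup_aZ_a$. For $w\in Z_a$ we have
\begin{equation}\label{eq:proj}
\pair\lambda w=\pair{\pi_a\lambda}\nu.
\end{equation}
A \emph{chamber} is a component of the complement of $\cZ$. A \emph{wall} in $Z_a$ is a component of $Z_a\setminus\bigcup_{b\ne a}Z_b$. The $u_a$ span $\bR\oplus\ft^*$, so the closure of a chamber contains no one-dimensional subspace. On a wall in $Z_a$ the numbers $\pair{a-b}\nu$, $b\neq a$, have constant non-zero signs. Hence so do the numbers $\pair{\alpha_j}\nu$, where the $\alpha_j$ are the weights of $N_a$.

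Define $\sigma\colon\cZ\to\bR$ by
\[ \sigma(w)=\tfrac12\sum_j|\pair{\alpha_j}\nu|\qquad(w\in Z_a). \]
If $w\in Z_a\cap Z_b$, then $F_a$ and $F_b$ lie in the same component of $M^\nu$, by Proposition \ref{prop:classical}(a) for the closure of $\exp(\bR\nu)$. The eigenvalues of $\nu$ on $TM$ are constant along that component, so $\sigma$ is well defined. Since the action is almost effective, $\sigma$ is a norm on each $Z_a$.

Let $w=(\eta,\nu)\notin\cZ$. On each component of $M^\nu$, the weight of $\nu$ on $H$ is one of the numbers $\pair a\nu$, and so differs from $\eta$. Let $M_w$ be the union of the components on which this weight is less than $\eta$. Choose an invariant open neighborhood $U$ of $M_w$ whose closure meets no other component, and define the formal series
\[ S_w=\sum_{k\in\bZ+\frac{n+1}2}h^{-k}\,\Ind_k(U,\nu). \]
By excision it does not depend on $U$.

For a wall $W\subset Z_a$, and a Laurent series $f$ in $x$ whose coefficients can be expanded as in \eqref{eq:expand}, we write
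\[ L_W(f)=\sum_kh^{-k}\big[\Res\,e^{k(x+a)}f\big]_\nu,\qquad(\eta,\nu)\in W. \]
Here $k$ runs over $\bZ+\frac{n+1}{2}$, unless the context shifts this coset by $\frac12$. Reindexing the sum gives
\begin{equation}\label{eq:module}
e^\lambda\,L_W(f)=L_W\big(\rho_a(e^\lambda)f\big)\qquad(\lambda\in\tfrac12\hL),
\end{equation}
where on the right the range of $k$ is shifted by the first coordinate of $\lambda$.

\begin{keylemma}
The series $S_w$ depends only on the chamber $\fc$ containing $w$; denote it by $S_\fc$. Let $\fc^+$ and $\fc^-$ be the chambers adjacent to a wall $W\subset Z_a$, with $u_a>0$ on $\fc^+$. Then
\[ S_{\fc^+}-S_{\fc^-}=L_W(\Psi_a/P_a). \]
This series is annihilated by $P$, and its exponents $\lambda$ satisfy $\pair\lambda w\le-\sigma(w)$ for every $w\in\overline W$.
\end{keylemma}

\begin{proof}
Let $w'=(\eta',\nu')$ be close to $w\notin\cZ$. There are finitely many isotropy algebras, so $M^{\nu'}\subset M^\nu$. The numbers $\pair{u_b}{w'}$ and $\pair{u_b}w$ have the same sign for each $b\in A$, so $M_{w'}=M^{\nu'}\cap M_w$. Hence one set $U$ serves along the whole segment from $w$ to $w'$, and the zeros in $U$ stay in $M_w$. Theorem \ref{thm:known}(b) gives $S_{w'}=S_w$.

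Choose $(\eta,\nu)\in W$ such that the numbers $\pair b\nu$, $b\in A$, are distinct. Then $M^\nu=M^T$. For small $\varepsilon>0$, the set $M_{(\eta+\varepsilon,\nu)}$ is the disjoint union of $M_{(\eta-\varepsilon,\nu)}$ and $F_a$. The formula for the jump follows from Theorem \ref{thm:known}(a) and (c).

By \eqref{eq:module}, $P\cdot L_W(\Psi_a/P_a)=L_W(\Psi_a)$. This vanishes because $\Psi_a$ has no pole at $x=0$.

Finally, choose the signs of the weights $\alpha_j$ of $N_a$ so that they are positive on $W$. By \eqref{eq:AS} and \eqref{eq:expand}, each exponent of the jump has the form
\[ \lambda=-ku_a-\sum_j(i_j+\tfrac12)\alpha_j,\qquad i_j\ge0. \]
Pairing with $w\in\overline W$ gives the inequality.
\end{proof}

\subsection{The index polynomial}
The next theorem is the basis of everything that follows. Part (a) alone would be an interpolation statement; the content lies in obtaining (a) and (b) together.

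\begin{theorem}\label{thm:psi}
Suppose that the action is almost effective and $r\ge2$. There is a Laurent polynomial $\psi\in R[h^{\pm1}]$ such that, for every $a\in A$,
\begin{enumerate}[label=\emph{(\alph*)}]
\item $\rho_a(\psi)\equiv\Psi_a$ modulo $x^{m_a}$, and in particular $\psi_a\in R$;
\item $\pi_a(\Newt(\psi))=\Newt(\psi_a)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first normalize the series $S_\fc$, one coefficient at a time. Fix $\lambda\in\frac12\hL$ and put
\[ O_\lambda=\{w\in\cZ:\pair\lambda w>-\sigma(w)\}. \]
This set is connected. Indeed, $\sigma$ is a norm on $Z_a$, so $Z_a\setminus O_\lambda$ is a closed convex cone containing no one-dimensional subspace. As $\dim Z_a=r\ge2$, its complement $Z_a\cap O_\lambda$ is connected. Moreover $\dim(Z_a\cap Z_b)\ge1$, so $Z_a\cap Z_b$ meets $O_\lambda$ for all $a$ and $b$.

Let $w\in O_\lambda$. Any two chambers whose closures contain $w$ are joined by a sequence of crossings of walls whose closures contain $w$. By the Key Lemma, these crossings do not change the coefficient of $e^\lambda$ in $S_\fc$. This coefficient is thus a well-defined function of $w\in O_\lambda$. It is locally constant, and hence equal to a constant $G_\lambda$. Put $E_\fc=S_\fc-\sum_\lambda G_\lambda e^\lambda$. By construction, each exponent $\lambda$ of $E_\fc$ satisfies
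\begin{equation}\label{eq:support}
\pair\lambda w\le-\sigma(w)\qquad\text{for all }w\in\partial\fc.
\end{equation}

Since $P$ annihilates all the jumps, the series $\psi=PE_\fc$ is independent of $\fc$. It involves only integer powers of $h$. Every $w\in\cZ$ lies in the boundary of some chamber, so \eqref{eq:support} shows that the exponents of $\psi$ satisfy
\begin{equation}\label{eq:delta}
\pair\lambda w\le\delta(w):=\tfrac12\sum_bm_b|\pair{u_b}w|-\sigma(w)\qquad\text{for all }w\in\cZ.
\end{equation}
The set $\cZ=-\cZ$ spans $\bR\oplus\ft$, so the exponents are bounded. Therefore $\psi\in R[h^{\pm1}]$.

We next prove (a). The cone $\overline\fc$ is the convex hull of its boundary. By \eqref{eq:support}, $E_\fc$ is supported in the cone $\{\lambda:\lambda\le0\text{ on }\fc\}$, which contains no one-dimensional subspace. The series supported in a translate of this cone form a ring. In that ring $P$ has an inverse $[P^{-1}]_\fc$, obtained by expanding each factor in a geometric series. Hence $E_\fc=\psi\,[P^{-1}]_\fc$.

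Take a wall $W\subset Z_a$, with adjacent chambers $\fc^\pm$. Cauchy's formula in the variable $e^{u_a}$ gives
\[
[\sh(u_a)^{-m_a}]_{\fc^+}-[\sh(u_a)^{-m_a}]_{\fc^-}
=\sum_{k\in\bZ+m_a/2}e^{-ku_a}\Res\frac{e^{kx}}{\sh(x)^{m_a}}
=L_W\big(\sh(x)^{-m_a}\big).
\]
The product of the other factors of $P^{-1}$ has the same expansion in both chambers. That expansion has finitely many terms in each degree with respect to a given $w\in W$, so \eqref{eq:module} applies to it term by term. We obtain $[P^{-1}]_{\fc^+}-[P^{-1}]_{\fc^-}=L_W(1/P_a)$, and therefore
\[ L_W(\Psi_a/P_a)=E_{\fc^+}-E_{\fc^-}=L_W(\rho_a(\psi)/P_a). \]
Expansion along $\nu$ is injective. So $\Res\,e^{kx}(\rho_a(\psi)-\Psi_a)/P_a$, which is a polynomial in $k$, vanishes for infinitely many $k$. Hence $(\rho_a(\psi)-\Psi_a)/P_a$ has no pole at $x=0$, which is (a).

For (b), note that $\psi_a\prod_j\sh(\alpha_j)=\pm\prod_{b\ne a}\sh(a-b)^{m_b}$. Thus, for $w\in Z_a$, the maximum of $\nu$ on $\Newt(\psi_a)$ is $\delta(w)$. By \eqref{eq:proj} and \eqref{eq:delta}, $\pi_a(\Newt(\psi))\subset\Newt(\psi_a)$. The reverse inclusion follows from (a) at $x=0$.
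\end{proof}

We call the polynomial just constructed the \emph{index polynomial} of $M$, and write $\Pi=\Newt(\psi)$. The proof shows that
\begin{equation}\label{eq:tight}
\max_{\lambda\in\Pi}\pair\lambda w=\delta(w)\qquad(w\in\cZ).
\end{equation}

\section{First applications}\label{sec:3}

\subsection{Roots of the defect}
Say that a direction $\beta$ is \emph{exotic at $a$} if $\psi_{a,\beta}\ne1$. Exotic directions do occur, as the examples in \cite{Petrie1} show. The arithmetic in the next lemma is also essentially from that paper.

\begin{lemma}\label{lem:roots}
Let $a\in A$, let $\beta$ be a direction, and put $s=e^\beta$. Let $D\ge0$ be the integer such that the extreme points of $A\cap(a+\bR\beta)$ differ by $\pm D\beta$.
\begin{enumerate}[label=\emph{(\alph*)}]
\item Up to a monomial, $\psi_{a,\beta}$ is a product of cyclotomic polynomials $\Phi_d(s)$ with $d\le D$. Moreover $\psi_{a,\beta}(1)=1$.
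\item If $a+\bR\beta$ contains at most two points of $A$, or if the weights of $N_a$ parallel to $\beta$ are all equal up to sign, then $\beta$ is not exotic at $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem \ref{thm:psi}, the product $\psi_a=\prod_\beta\psi_{a,\beta}$ is a Laurent polynomial. The zeros and poles of different factors lie on hypersurfaces with no common component, so each factor is a Laurent polynomial. Up to a monomial it equals $\prod_i(s^{d_i}-1)/(s^{d_i'}-1)$, and $d_i\le D$. This gives the first assertion. The numbers $\psi_{a,\beta}(1)$ are then positive integers whose product is $1$, so each equals $1$.

In (b), either all the $d_i$ are equal or all the $d_i'$ are equal. In both cases, the absence of a pole at a primitive $d_i'$-th root of unity shows that $d_i'$ divides $d_i$ for each $i$. Since $\prod_id_i/d_i'=1$, we get $d_i'=d_i$.
\end{proof}

\subsection{A criterion at one fixed point}

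\begin{proposition}\label{prop:thin}
Suppose that, for some $b\in A$, the exotic directions at $b$ do not span $\ft^*$. Then $\psi\in R$, and so $\Psi_a=\psi$ for all $a\in A$.
\end{proposition}

\begin{proof}
The polytope $\pi_b(\Pi)=\Newt(\psi_b)$ has dimension less than $r$. Hence the vector space $V$ parallel to $\Pi$ is a proper subspace of $\bR\oplus\ft^*$. Choose $c\in A$ with $u_c\notin V$. Then $\pi_c$ is injective on $V$, and it matches the terms of $\psi$ bijectively with those of $\psi_c$.

For each direction $\beta$ that is exotic at $c$, write $\psi_{c,\beta}$ as a monomial times $g_\beta(e^{j_\beta\beta})$. Here $j_\beta$ is a positive integer, and $g_\beta$ is a monic polynomial with non-zero constant term whose exponents have greatest common divisor $1$. The terms of $\psi_c$ on an edge of $\Newt(\psi_c)$ parallel to $\beta$ add up to a monomial times $g_\beta(e^{j_\beta\beta})$. So $j_\beta\beta$ is an integral combination of differences of exponents of $\psi_c$. Its preimage $\chi_\beta\in V$ is then an integral combination of differences of exponents of $\psi$. In particular, the first coordinate of $\chi_\beta$ is an integer. Transporting the factorization of $\psi_c$ through $\pi_c$, we obtain
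\begin{equation}\label{eq:split}
\psi=e^{\lambda_0}\prod_\beta g_\beta(e^{\chi_\beta})
\end{equation}
for some exponent $\lambda_0$.

Suppose that some $\chi_\beta$ has first coordinate $\kappa\ne0$. The polynomial $g_\beta$ is a non-empty product of cyclotomic polynomials, and $g_\beta(1)=1$. Now $\Phi_1(1)=0$, and $\Phi_d(1)=p$ when $d$ is a power of a prime $p$. So $g_\beta$ has a factor $\Phi_d$ with $d\ge6$.

Let $D>0$ be the integer attached in Lemma \ref{lem:roots} to the line $\ell=c+\bR\beta$. For $a\in A\cap\ell$ we have
\[ \pi_a(\chi_\beta)=j_\beta\beta+\kappa(a-c)=i_a\beta,\qquad i_a\in\bZ. \]
The values of $i_a$ at the two extreme points differ by $|\kappa|D\geq D$. Choose the extreme point $a$ so that $|i_a|\ge D/2$. By \eqref{eq:split}, $\psi_a$ is divisible by $\Phi_d(e^{i_a\beta})$, and hence by $\Phi_{d|i_a|}(e^\beta)$. This factor must divide $\psi_{a,\beta}$. But $d|i_a|\ge3D>D$, which contradicts Lemma \ref{lem:roots}(a).

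Therefore $\psi=h^\mu\phi$ with $\mu\in\bZ$ and $\phi\in R$. The polynomials $\psi_a=e^{\mu a}\phi$ are all symmetric, and $A$ has more than one point. So $\mu=0$.
\end{proof}

\begin{corollary}\label{cor:local}
Let a torus $T$ of rank at least $2$ act almost effectively on a cohomology projective space. At a fixed point, consider the non-zero weights $\alpha$ for which some multiple $t\alpha$, with $t\neq0,\pm1$, is also a weight. If at one fixed point these weights do not span $\ft^*$, then \eqref{eq:P} holds.
\end{corollary}

\begin{proof}
Combine Lemma \ref{lem:roots}(b), Proposition \ref{prop:thin} and Lemma \ref{lem:enough}.
\end{proof}

\section{Pontryagin classes and tori of rank four}\label{sec:4}

This section removes the hypothesis on the weights when the rank is at least four.

\begin{theorem}\label{thm:main}
Let $M$ be a closed smooth $2n$-manifold with $H^*(M;\bZ)=\bZ[x]/(x^{n+1})$, where $\deg x=2$. If a torus of rank $r\ge4$ acts smoothly and almost effectively on $M$, then $p(M)=(1+x^2)^{n+1}$.
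\end{theorem}

The plan is to apply Proposition \ref{prop:thin} to submanifolds $M_Q$, with one flat $Q$ through each line. This determines the faces of $\Pi$ that correspond to lines. These faces can then be compared with one another by moving inside $\cZ$.

\subsection{Proof of Theorem \ref{thm:main}: the defect along a line}
We use the Sylvester--Gallai theorem (see \cite{BM}): if a finite subset of a real projective space is not collinear, then some projective line contains exactly two of its points.

\begin{lemma}\label{lem:line}
Let $\ell$ be a line with direction $\beta$. There is $g_\ell\in R$ such that $\epsilon_a=1$ and $\Psi_{a,\beta}=g_\ell$ for all $a\in A\cap\ell$.
\end{lemma}

\begin{proof}
The two-dimensional affine subspaces containing $\ell$ form a real projective space of dimension $r-2\ge2$. Those that are flats form a finite spanning subset. By the Sylvester--Gallai theorem, there is a three-dimensional flat $Q$ that contains exactly two planes $Q_1,Q_2$ through $\ell$. Thus $A\cap Q\subset Q_1\cup Q_2$.

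Choose $b\in(A\cap Q_1)\setminus\ell$. Let $\gamma$ be a direction parallel to $Q$ but not to $Q_1$. Then $b+\bR\gamma$ meets $Q_1$ only at $b$, and meets $Q_2$ at most once. By Lemma \ref{lem:roots}(b), $\gamma$ is not exotic at $b$. So the exotic directions of $M_Q$ at $b$ are all parallel to $Q_1$. Proposition \ref{prop:thin}, applied to $M_Q$, provides $\phi\in R$ with
\begin{equation}\label{eq:Q}
\epsilon_a\prod_{\gamma\parallel Q}\Psi_{a,\gamma}=\phi\qquad\text{for all }a\in A\cap Q.
\end{equation}

Set $x=0$ in \eqref{eq:Q}. The factor $\psi_{a,\beta}$ is determined up to a monomial by the zeros of $\phi$, and it is symmetric. It is therefore independent of $a\in A\cap\ell$; call it $g_\ell$.

Now divide \eqref{eq:Q} by its value at $x=0$, and take logarithms in $K[x]/(x^{m_a})$:
\[ \log\epsilon_a+\sum_{\gamma\parallel Q}\log(\Psi_{a,\gamma}/\psi_{a,\gamma})=0. \]
For a positive integer $d$, the expression
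\[ \frac{\sh(y+d\gamma)}{\sh(d\gamma)}=\cosh\frac y2+\frac{e^{d\gamma}+1}{e^{d\gamma}-1}\,\sinh\frac y2 \]
tends to $e^{y/2}$ as $e^\gamma\to\infty$, and to $e^{-y/2}$ as $e^\gamma\to0$. So each coefficient of $\log(\Psi_{a,\gamma}/\psi_{a,\gamma})$ is a rational function of $e^\gamma$, with finite and opposite values at $0$ and $\infty$. It has no pole in $\bC^\times$, because the terms of the other directions could not cancel it. It is therefore constant, and hence zero. We conclude that $\Psi_{a,\gamma}=\psi_{a,\gamma}$ for each $\gamma$ parallel to $Q$, and then that $\epsilon_a=1$.
\end{proof}

By \eqref{eq:product}, the lemma implies
\begin{equation}\label{eq:noX}
\Psi_a=\psi_a\qquad\text{for all }a\in A.
\end{equation}
It remains to compare the polynomials $\psi_{a,\beta}$ and $\psi_{b,\beta}$ when $a-b$ is not parallel to $\beta$.

\subsection{Faces of the Newton polytope}
Let $\psi$ again be the index polynomial of $M$. For $w\in\bR\oplus\ft$, let $\Pi_w=\Newt(\psi_w)$ be the face of $\Pi$ on which $w$ is maximal. Put $A_w=\{a\in A:w\in Z_a\}$.

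\begin{lemma}\label{lem:face}
If $A_w=A\cap\ell$ for a line $\ell$, then $\psi_w$ is a monomial times $g_\ell$. In particular, the first coordinate is constant on $\Pi_w$.
\end{lemma}

\begin{proof}
Write $w=(\eta,\nu)$, and let $\beta$ be the direction of $\ell$. The manifold $M_\ell$ is a component of $M^\nu$. Give its normal bundle $N_\ell$ the invariant complex structure for which the weights of $\nu$ are positive. Identify $H_T^2(M_\ell;\bZ)=\bZ x_T\oplus\Lambda$ with $\hL$, and define
\[ \lambda=\frac12\Big(\sum_{b\notin\ell}\sgn\pair{u_b}w\,m_bu_b-c_1^T(N_\ell)\Big)\in\tfrac12\hL. \]
Proposition \ref{prop:classical}(c), applied to $M$ and to $M_\ell$, gives $w_2(N_\ell)=\big(\sum_{b\notin\ell}m_b\big)x$. So the first coordinate of $\lambda$ is an integer.

Let $a\in A\cap\ell$. By Lemma \ref{lem:line}, $\Psi_a=g_\ell\prod_{\gamma\ne\beta}\Psi_{a,\gamma}$. Each direction $\gamma\neq\beta$ that occurs at $a$ has $\pair\gamma\nu\neq0$, and we choose its sign so that $\pair\gamma\nu>0$. Every factor $\sh(y)$ in the expression \eqref{eq:factor} for $\Psi_{a,\gamma}$ then has leading part $e^{y/2}$ along $\nu$. So the leading part of $\Psi_a$ along $\nu$ is $\rho_a(e^\lambda)g_\ell$, and its degree is $\delta(w)$. On the other hand, by \eqref{eq:proj} and \eqref{eq:tight}, the part of $\rho_a(\psi)$ of degree $\delta(w)$ is $\rho_a(\psi_w)$. Theorem \ref{thm:psi}(a) now shows that
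\[ \Delta=\psi_w-e^\lambda g_\ell\in R[h^{\pm1}] \]
vanishes to order at least $m_a$ at $h=e^a$. Consequently $\Delta$ is divisible by $P_\ell=\prod_{a\in A\cap\ell}(h-e^a)^{m_a}$.

Fix $a\in A\cap\ell$. By Theorem \ref{thm:psi}(b), $\pi_a(\Pi_w)$ is the face of $\Newt(\psi_a)$ on which $\nu$ is maximal. That face is the segment $\Newt(e^{\pi_a\lambda}g_\ell)$, so this segment contains $\pi_a(\Newt(\Delta))$. In the notation of \eqref{eq:factor}, its length in units of $\beta$ is $\sum_id_i-\sum_id_i'$. But $\pi_a(\Newt(P_\ell))$ is a segment of the greater length $\sum_id_i$. Newton polytopes add under multiplication, so $\Delta$ cannot be a non-zero multiple of $P_\ell$. Hence $\Delta=0$.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm:main}}
Let $\cZ'$ be the set of $w\in\cZ$ for which $A_w$ spans a point or a line. It is obtained from $\cZ$ by removing finitely many subspaces of codimension at least $3$ in $\bR\oplus\ft$. Each set $Z_a\cap\cZ'$ is connected, and any two of them meet. So $\cZ'$ is connected.

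We claim that, for each $w\in\cZ'$, the first coordinate takes a single value $\mu(w)$ on $\Pi_w$. If $A_w$ spans a line, this is Lemma \ref{lem:face}. Otherwise $w$ lies in a wall $W$, and $\delta$ is linear on $\overline W$. Let $\lambda\in\Pi_w$. The linear function $\delta-\pair\lambda{\cdot}$ is non-negative on $\overline W$ and vanishes at the interior point $w$. It therefore vanishes on $\overline W$. By \eqref{eq:tight}, $\Pi_w\subset\Pi_{w'}$ for every $w'\in\overline W$. If $w'$ is a generic point of a facet of $\overline W$, then $A_{w'}$ spans a line, and the claim follows.

For $w'$ close to $w$ we have $\Pi_{w'}\subset\Pi_w$. So the function $\mu$ is locally constant on $\cZ'$, and hence constant. Let $\phi\in R$ be the coefficient of $h^\mu$ in $\psi$. We have shown that
\[ \psi_w=h^\mu\phi_\nu\qquad\text{for all }w=(\eta,\nu)\in\cZ'. \]

Fix a direction $\beta$. Choose $\nu\in\ft$ that annihilates $\beta$, but no difference of points of $A$ that is not parallel to $\beta$. For every $a\in A$, the point $w=(\pair a\nu,\nu)$ then lies in $\cZ'$. Applying $\rho_a$ at $x=0$ and using \eqref{eq:tight}, we find
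\[ (\psi_a)_\nu=e^{\mu a}\phi_\nu. \]
By \eqref{eq:product} and Lemma \ref{lem:roots}(a), the left side is a monomial times $\psi_{a,\beta}$. So the polynomials $\psi_{a,\beta}$, $a\in A$, agree up to monomials. They are symmetric, and therefore equal.

This holds for every $\beta$, so $\psi_a$ is independent of $a$. By \eqref{eq:noX}, the hypothesis of Lemma \ref{lem:enough} is satisfied, and \eqref{eq:P} follows. \qed

\begin{corollary}\leavevmode
\begin{enumerate}[label=\emph{(\alph*)}]
\item If a cohomology projective space does not satisfy \eqref{eq:P}, then every compact Lie group acting effectively on it has rank at most $3$ and dimension at most $21$.
\item For each $n$, only finitely many diffeomorphism types of homotopy $\CP^n$ admit an effective action of a torus of rank $4$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), the largest compact Lie algebras of rank at most $3$ are $\mathfrak{so}(7)$ and $\mathfrak{sp}(3)$, of dimension $21$. In (b) the action has a fixed point, so $n\ge4$. A closed simply connected manifold of dimension at least $5$ is determined, up to finitely many possibilities, by its homotopy type and its rational Pontryagin classes \cite{Sullivan}.
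\end{proof}

\begin{remark}
The assumption $r\ge4$ enters only through the Sylvester--Gallai theorem in Lemma \ref{lem:line}. The rest of the argument shows that \eqref{eq:P} holds for $r=2$ or $3$ whenever the conclusion of that lemma does. For $r=1$ the method stops earlier, because the sets $O_\lambda$ in the proof of Theorem \ref{thm:psi} are disconnected.
\end{remark}

\appendix

\section{Proof of Proposition \ref{prop:classical}}\label{app}

Choose a circle in $T$ with the same fixed set as $T$. The fixed components of a circle action on an integral cohomology $\CP^n$ are integral cohomology projective spaces, and $x$ restricts to a generator on each of them \cite[Chapter VII, Theorem 5.1]{Bredon}.

By the Leray--Hirsch theorem, $H_T^*(M;\bZ)$ is free over $\Sym(\Lambda)$ with basis $1,x_T,\dots,x_T^n$. Let $\mathbb F$ be the fraction field of $\Sym(\Lambda)$. The localization theorem gives
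\[ H_T^*(M;\bZ)\otimes_{\Sym(\Lambda)}\mathbb F\cong\prod_F\mathbb F[x]/(x^{m_F}), \]
where $F$ runs over the fixed components and $m_F=1+\frac12\dim F$. On a component of weight $a$, the class $x_T$ restricts to $x+a$. Since $x_T$ generates this algebra, the weights are distinct. Comparing dimensions gives $\sum_am_a=n+1$.

The equivariant Poincar\'e dual of $F_a$ is a polynomial in $x_T$ of degree $n+1-m_a$. It is monic, because $\int_{F_a}x^{m_a-1}=\int_Mx^n=1$. It restricts to zero on each $F_b$ with $b\ne a$, so it equals $\prod_{b\ne a}(x_T-b)^{m_b}$. Restricting it to a point of $F_a$ gives the Euler class in (b).

Finally, the total Steenrod square of $x$ is $x+x^2$, as in $\CP^n$. Wu's formula gives $w(M)=(1+x)^{n+1}$, which proves (c). \qed

\begin{thebibliography}{99}

\bibitem{Atiyah} M.~F. Atiyah, \emph{Elliptic operators and compact groups}, Lecture Notes in Math. 401, Springer, 1974.

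\bibitem{AH} M.~F. Atiyah and F. Hirzebruch, \emph{Spin-manifolds and group actions}, in: Essays on Topology and Related Topics, Springer, 1970.

\bibitem{AS} M.~F. Atiyah and I.~M. Singer, \emph{The index of elliptic operators III}, Ann. of Math. 87 (1968).

\bibitem{BM} P. Borwein and W.~O.~J. Moser, \emph{A survey of Sylvester's problem and its generalizations}, Aequationes Math. 40 (1990).

\bibitem{Braverman} M. Braverman, \emph{Index theorem for equivariant Dirac operators on noncompact manifolds}, K-Theory 27 (2002).

\bibitem{Bredon} G.~E. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem{Dejter} I.~J. Dejter, \emph{Smooth $S^1$-manifolds in the homotopy type of $\CP^3$}, Michigan Math. J. 23 (1976).

\bibitem{DW} A. Dessai and B. Wilking, \emph{Torus actions on homotopy complex projective spaces}, Math. Z. 247 (2004).

\bibitem{Hattori} A. Hattori, \emph{$\mathrm{Spin}^c$-structures and $S^1$-actions}, Invent. Math. 48 (1978).

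\bibitem{HY} A. Hattori and T. Yoshida, \emph{Lifting compact group actions in fiber bundles}, Japan. J. Math. 2 (1976).

\bibitem{Hsiang} W.-C. Hsiang, \emph{A note on free differentiable actions of $S^1$ and $S^3$ on homotopy spheres}, Ann. of Math. 83 (1966).

\bibitem{James} D.~M. James, \emph{Smooth $S^1$ actions on homotopy $\CP^4$'s}, Michigan Math. J. 32 (1985).

\bibitem{KWW} L. Kennard, M. Wiemeler and B. Wilking, \emph{Splitting of torus representations and applications in the Grove symmetry program}, arXiv:2106.14723.

\bibitem{LRS} Y. Loizides, R. Rodsphon and Y. Song, \emph{A KK-theoretic perspective on deformed Dirac operators}, Adv. Math. 380 (2021).

\bibitem{Masuda} M. Masuda, \emph{On smooth $S^1$-actions on cohomology complex projective spaces. The case where the fixed point set consists of four connected components}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 28 (1981).

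\bibitem{Paradan} P.-\'E. Paradan, \emph{Localization of the Riemann--Roch character}, J. Funct. Anal. 187 (2001).

\bibitem{Petrie1} T. Petrie, \emph{Smooth $S^1$ actions on homotopy complex projective spaces and related topics}, Bull. Amer. Math. Soc. 78 (1972).

\bibitem{Petrie2} T. Petrie, \emph{Torus actions on homotopy complex projective spaces}, Invent. Math. 20 (1973).

\bibitem{Sullivan} D. Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. IH\'ES 47 (1977).

\bibitem{Witten} E. Witten, \emph{Fermion quantum numbers in Kaluza--Klein theory}, in: Shelter Island II, MIT Press, 1985.

\end{thebibliography}

\end{document}
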